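\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Supp}{{\rm Supp}}
\newcommand{\BM}{{\rm BM}}
\newcommand{\id}{{\rm id}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\kh}{\mathcal{H}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kp}{\mathcal{P}}
\newcommand{\kt}{\mathcal{T}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\mathfrak{h}}
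\renewcommand{\cong}{\simeq}

\begin{document}

\title{Motives of derived equivalent irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent varieties of any dimension have isomorphic Chow motives if their Albanese maps have fibres of dimension at most two. We also show that Bloch's conjecture for derived autoequivalences, in its unipotent form, is equivalent to the nilpotence conjecture.
\end{abstract}

\maketitle

Let $X$ and $Y$ be smooth complex projective varieties of dimension $n$. An equivalence $\Db(X)\cong\Db(Y)$ identifies their rational Chow motives once Tate twists are ignored. Orlov \cite{Or} conjectured that in fact $\hh(X)\cong\hh(Y)$. He proved this when the support of the Fourier--Mukai kernel has dimension $n$, in which case the middle component of its Mukai vector is an isomorphism. Huybrechts \cite{Huy} settled the case of K3 surfaces, and the conjecture holds for all surfaces, see \cite[\S 2.4]{Huy} and \cite{FV}. It also holds for abelian varieties, whose derived partners are isogenous to them.

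In higher dimensions there are results for hyperk\"ahler varieties \cite{MSY} and results on coarser invariants, such as Hodge numbers and invariants of the Albanese map \cite{Ab,CLP,CP,PS}. Two difficulties stand in the way of the conjecture itself. The first is to find a candidate: from dimension three on, the middle component of the Mukai vector can fail to be an isomorphism for every twist of the kernel by line bundles \cite{MTY}. The second is to pass from cohomology to rational equivalence without knowing that the motives are finite-dimensional.

\medskip

We overcome both for varieties that are at most two-dimensional over their Albanese variety.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be smooth complex projective varieties with an exact $\CC$-linear equivalence $\Db(X)\cong\Db(Y)$.
\begin{enumerate}
\item[(i)] If all fibres of the Albanese maps of $X$ and $Y$ have dimension at most two, then
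$$\hh(X)\cong\hh(Y)$$
in the category of rational Chow motives.
\item[(ii)] If the general fibre of the Albanese map of $X$ over its image has dimension at most two, then an algebraic correspondence induces an isomorphism $\CH_0(X)_\QQ\cong\CH_0(Y)_\QQ$.
\end{enumerate}
\end{thm}

Part (i) contains the cases of surfaces and of abelian varieties. There is no condition on $n$, on the singularities of the fibres, or on the kernel, whose support may be all of $X\times Y$. A more flexible version is given in Theorem \ref{thm:general}.

This falls short of Orlov's conjecture in general, and the argument does not apply to simply connected Calabi--Yau threefolds. Our second result measures the difficulty of passing from cohomology to Chow groups for arbitrary kernels. For K3 surfaces, the action of autoequivalences on Chow groups has been studied as a case of Bloch's conjecture, see \cite{CL,HuyJEMS}. In arbitrary dimension, this case already contains the nilpotence conjecture for all correspondences.

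\begin{thm}\label{thm:nil}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] For every smooth complex projective variety $X$, every autoequivalence of $\Db(X)$ acting trivially on $H^*(X,\QQ)$ acts unipotently on $\CH^*(X)_\QQ$.
\item[(ii)] Every homologically trivial endomorphism of a rational Chow motive over $\CC$ is nilpotent.
\end{enumerate}
\end{thm}

\section{From the Albanese map to Chow motives}

We work over $\CC$. Chow groups and (co)homology have rational coefficients, and all functors are derived. The varieties $X$ and $Y$ are connected of dimension $n$. A correspondence of degree $i$ from $X$ to $Y$ is a class in $\CH^{n+i}(X\times Y)$. We use the theorem of Voevodsky and Voisin \cite{Voe,Voi}: an algebraically trivial self-correspondence of degree zero is nilpotent.

\subsection{} Let $f\colon X\to S$ and $g\colon Y\to S$ be morphisms to a projective variety. A \emph{relative correspondence} of degree $i$ is a class in $\CH_{n-i}(X\times_SY)$. Relative correspondences can be composed \cite{CH}. Composition is compatible with algebraic equivalence, with restriction to open subsets of $S$, and with push-forward to $X\times Y$. For $\alpha$ of degree $i$ we put $\alpha^\dagger=(-1)^i\,{}^t\alpha$, and we extend this linearly.

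Suppose that $\kf\in\Db(X\times Y)$ is set-theoretically supported on $X\times_SY$. The localized Chern character defines a Mukai vector
$$v(\kf)={\rm ch}(\kf)\sqrt{{\rm td}(X\times Y)}\in\CH_*(X\times_SY).$$
By Riemann--Roch \cite[Ch.\ 18]{Ful}, it takes convolution of kernels to composition of correspondences. A torsion line bundle on the graph of an $S$-automorphism has the class of the graph as its Mukai vector.

The kernel $\kf^R$ of the right adjoint is the transpose of $\kf^*\otimes\omega_X[n]$. Hence $v(\kf^R)=v(\kf)^\dagger\cdot\exp((K_X-K_Y)/2)$. If $\kf\otimes\omega_X\cong\kf\otimes\omega_Y$, then $(K_X-K_Y)\cdot v(\kf)=0$, and therefore
\begin{equation}\label{eqn:adj}
v(\kf^R)=v(\kf)^\dagger.
\end{equation}

\subsection{} The kernel of an equivalence need not be supported on a fibre product over the Albanese variety, as the Poincar\'e bundle shows. We replace it by a kernel that is so supported, at the price of being invertible only up to a finite group.

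\begin{prop}\label{prop:kernel}
Let $\ke$ be the kernel of an equivalence $\Phi\colon\Db(X)\to\Db(Y)$. There exist
\begin{itemize}
\item an abelian variety $A$ and morphisms $f\colon X\to A$, $g\colon Y\to A$ inducing isogenies $\Alb(X)\to A$ and $\Alb(Y)\to A$,
\item a finite group $\Gamma$ with homomorphisms to $\Aut^0(X)$ and $\Aut^0(Y)$,
\item a complex $\kf$ supported on $\Supp(\ke)\cap(X\times_AY)$ with $\kf\otimes\omega_X\cong\kf\otimes\omega_Y$,
\end{itemize}
such that
\begin{equation}\label{eqn:conv}
\kf^R\circ\kf\cong\bigoplus_{a\in\Gamma}L_a,\qquad\kf\circ\kf^R\cong\bigoplus_{a\in\Gamma}M_a,
\end{equation}
where $L_a$ and $M_a$ are torsion line bundles on the graphs of $a$ in $X\times X$ and $Y\times Y$.
\end{prop}

We use Rouquier's theorem \cite[Thm.\ 4.18]{Rou}, see also \cite[Lem.\ 3.1]{PS}. If a pair $(\sigma,L)$ is viewed as the functor $\sigma_*(L\otimes-)$, then conjugation by $\Phi$ is an isomorphism of algebraic groups
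$$F\colon\Aut^0(X)\times\Pic^0(X)\to\Aut^0(Y)\times\Pic^0(Y).$$
Restrictions on the support of $\ke$ of the kind obtained in Step 1 are known, cf.\ \cite{CLP,LO}. The computations on abelian varieties go back to Mukai \cite{Mu}.

\begin{proof}
\emph{Step 1.} Write $F(\id,\alpha)=(\pi(\alpha),\beta(\alpha))$ for $\alpha\in\Pic^0(X)$. Then
\begin{equation}\label{eqn:rou}
(\id\times\pi(\alpha))_*\ke\cong\ke\otimes(\alpha\boxtimes\beta(\alpha)^{-1}).
\end{equation}
Let $K$ be the identity component of $\ker(\pi)$. Choose a complementary abelian subvariety $P\subset\Pic^0(X)$, of dimension $d$, and put $A=\widehat K\times\widehat P$. Fix $(x_0,y_0)\in\Supp(\ke)$ and use $x_0,y_0$ as base points for the Albanese maps. The duals of $K\times P\to\Pic^0(X)$ and of its composition with $\beta$ define
$$f=(f_K,f_P)\colon X\to A,\qquad g=(g_K,g_P)\colon Y\to A.$$
Set $\delta_K(x,y)=f_K(x)-g_K(y)$ and $\delta_P(x,y)=f_P(x)-g_P(y)$.

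By (\ref{eqn:rou}), every cohomology sheaf $\kh$ of $\ke$ is invariant under tensoring with $\delta_K^*\Pic^0(\widehat K)$. For $m\gg0$, the sheaf $R^0\delta_{K*}(\kh(m))$ has support $\delta_K(\Supp(\kh))$ and is invariant under tensoring with $\Pic^0(\widehat K)$. Such a sheaf has finite support \cite{Mu}. As $\End(\ke)=\CC$, the support of $\ke$ is connected. Hence $\delta_K$ vanishes on it.

\emph{Step 2.} The group $P$ acts on $Y$ through $\pi$. Its stabilizers are finite, because stabilizers in $\Aut^0(Y)$ are affine. Let $\tau$ be the automorphism $(a,x,y)\mapsto(a,x,a\cdot y)$ of $P\times X\times Y$, let ${\rm pr}$ be the projection to $X\times Y$, and let $\kl$ be the pull-back of the normalized Poincar\'e bundle under $\id_P\times\delta_P$.

By (\ref{eqn:rou}), the complexes $\tau_*{\rm pr}^*\ke$ and ${\rm pr}^*\ke\otimes\kl$ are isomorphic on every fibre over $P$. We have ${\rm Ext}^{<0}(\ke,\ke)=0$ and $\End(\ke)=\CC$. So by cohomology and base change their relative $\Hom$ is a line bundle $N$ on $P$, and evaluation is an isomorphism
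\begin{equation}\label{eqn:family}
N\otimes\tau_*{\rm pr}^*\ke\cong{\rm pr}^*\ke\otimes\kl.
\end{equation}

Now replace $\ke$ by $\ke\otimes M^k$, with $M$ ample on $Y$. This changes $\beta$, $g$ and $\kl$, but not $\pi$ or $\Supp(\ke)$. Since $\kl$ is always trivial on $P\times\{(x_0,y_0)\}$, the bundle $N$ is replaced by $N\otimes o^*M^{-k}$, where $o(a)=(-a)\cdot y_0$. The morphism $o$ is finite. We may therefore assume that $N^{-1}$ is ample. Let $\Gamma$ be the kernel of the associated isogeny $\phi_N\colon P\to\widehat P$.

\emph{Step 3.} Let $\mu\colon P\times Y\to Y$ be the action. For $Q\in\Db(P)$, consider the endofunctor $C_Q=\mu_*(Q\boxtimes-)$ of $\Db(Y)$. We define $\kf$ as the kernel of $C_N\circ\Phi$, which is the direct image under ${\rm pr}$ of the left-hand side of (\ref{eqn:family}). The direct image of the Poincar\'e bundle on $\widehat P$ is $\ko_0[-d]$. So the right-hand side gives
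$$\kf\cong\ke\otimes\delta_P^*\ko_0[-d].$$
Together with Step 1, this proves the assertion on the support. The isomorphism $\ke\otimes\omega_X\cong\ke\otimes\omega_Y$, valid for every equivalence, induces the one for $\kf$.

The right adjoint of $C_N$ is $C_{N'}$ with $N'=(-1)^*N^{-1}[d]$. Composition of the functors $C_Q$ corresponds to the Pontryagin product, and
$$N*N'\cong N'*N\cong N\otimes\phi_N^*\ko_0\cong\ko_\Gamma.$$
Hence $\kf\circ\kf^R$ and $\kf^R\circ\kf$ are the kernels of
$$\bigoplus_{a\in\Gamma}\pi(a)_*\qquad\text{and}\qquad\bigoplus_{a\in\Gamma}\Phi^{-1}\circ\pi(a)_*\circ\Phi.$$
The summands on the right are given by the elements $F^{-1}(\pi(a),\ko_Y)$, which have finite order. Their first components define the action of $\Gamma$ on $X$, and (\ref{eqn:conv}) follows.

Finally, (\ref{eqn:conv}) shows that $\Supp(\kf)$ surjects onto $X$ and $Y$. Thus $g(Y)=f(X)$. The map $\Alb(X)\to A$ is an isogeny by construction, so $g(Y)$ generates $A$. Since $q(X)=q(Y)$ by \cite{PS}, the map $\Alb(Y)\to A$ is an isogeny too.
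\end{proof}

From now on, $f\colon X\to S$ and $g\colon Y\to S$ are any morphisms to a projective variety for which $\kf$ is supported on $X\times_SY$. For example, one can take $S=A$. By (\ref{eqn:conv}), we have $f(X)=g(Y)$ and $\Gamma$ acts over $S$. Let $p$ and $q$ be the averages of the graphs of its elements on $X$ and on $Y$. These are relative projectors, and $u=v(\kf)$ satisfies
\begin{equation}\label{eqn:unitary}
u^\dagger u=|\Gamma|\,p,\qquad uu^\dagger=|\Gamma|\,q
\end{equation}
by (\ref{eqn:adj}) and (\ref{eqn:conv}). It follows that $up=qu$. We replace $u$ by $qup$, which preserves (\ref{eqn:unitary}).

As absolute correspondences, $p$ and $q$ are the identities. Indeed, $\Gamma$ acts through $\Aut^0$, so $\Delta_X-p$ and $\Delta_Y-q$ are algebraically trivial projectors on $X$ and $Y$. They vanish by \cite{Voe,Voi}.

\subsection{} Let $S^\circ\subset S$ be an open subset meeting $f(X)$, with preimages $X^\circ$ and $Y^\circ$. We assume that $f\colon X^\circ\to S^\circ$ satisfies the following condition, and that $g\colon Y^\circ\to S^\circ$ does as well.
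\begin{enumerate}
\item[$(*)$] We have $\dim f(X^\circ)\geq n-2$, and $2\dim T-\dim f(T)\leq n+1$ for every irreducible closed subvariety $T\subsetneq X^\circ$.
\end{enumerate}
The condition holds if all fibres have dimension at most two. It also holds for semismall maps.

Put $V=X^\circ\sqcup Y^\circ$, with its map $h$ to $S^\circ$, and $Z=V\times_{S^\circ}V$. A component of $Z$ with projections $T_1,T_2\subset V$ has dimension at most $\dim T_1+\dim T_2-\dim h(T_1)$. So $(*)$ gives
$$\dim Z\leq n+2.$$
Relative correspondences of negative degree are thus combinations of components and divisors of $Z$. They are controlled by the following form of the Lefschetz $(1,1)$-theorem, cf.\ \cite[\S 7]{Ja}.

\begin{lem}\label{lem:div}
Let $Z$ be quasi-projective of dimension at most $m$, and let $k\geq m-1$. The cycle class map identifies $\CH_k(Z)/{\rm alg}$ with the space of Hodge classes $\Hom_{\rm MHS}(\QQ(k),H^{\BM}_{2k}(Z))$.
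\end{lem}

\begin{proof}
Only $k=m-1$ needs an argument. Choose a smooth open $U\subset Z$ of pure dimension $m$, possibly empty, whose complement $Z_0$ has dimension at most $k$. Then $H^{\BM}_{2k}(Z_0)$ is the space of $k$-cycles on $Z_0$. Let $\overline U$ be a smooth projective compactification of $U$ that maps to a projective closure of $Z$.

By the localization sequence, the lowest weight part of $H^{\BM}_{2k}(Z)$ is a quotient of the polarizable Hodge structure $H_{2k}(\overline U)\oplus H^{\BM}_{2k}(Z_0)$. Hodge classes lift to this sum, where they are algebraic.

For injectivity, let $z$ be a cycle with trivial class, and shrink $U$ so that $z$ lies on $Z_0$. Then $z$ is the boundary of a class $\xi\in H^{\BM}_{2k+1}(U)$. The boundary of $\xi$ on $\overline U\setminus U$ is a homologically trivial divisor on $\overline U$, hence algebraically trivial. Its image in $\CH_k(Z)$ is $z$.
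\end{proof}

\subsection{} Let $e=p+q$ and consider the graded ring
$$R=\bigoplus_iR^i,\qquad R^i=e\circ\big(\CH_{n-i}(Z)/{\rm alg}\big)\circ e.$$
There is an identification $H^{\BM}_{2n-2i}(Z)\cong\Hom(h_*\QQ_V,h_*\QQ_V[2i])$, under which the cycle class map respects composition \cite{CH}.

By Saito's theorems \cite{Sa1,Sa2}, the complex of mixed Hodge modules $h_*\QQ_V[n]$ is the direct sum of its shifted cohomology objects. The $j$-th one is semisimple and pure of weight $n+j$. Denote its $\Gamma$-invariant part by $\kp^j=\kp^j_X\oplus\kp^j_Y$. A $\Gamma$-invariant ample class defines an element $\ell\in R^1$, and the relative hard Lefschetz theorem gives $\ell^j\colon\kp^{-j}\cong\kp^j(j)$ for $j\geq0$. Cycles induce morphisms of Hodge modules, so there is a homomorphism of graded rings
$$\rho\colon R\to B,\qquad B^i=\bigoplus_j\Hom(\kp^j,\kp^{j+2i}(i)).$$

By the decomposition theorem, an element of $B^i$ lifts to a morphism $h_*\QQ_V\to h_*\QQ_V(i)[2i]$ of complexes of mixed Hodge modules. Its class in $H^{\BM}_{2n-2i}(Z)$ is a Hodge class. Lemma \ref{lem:div} therefore shows:
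\begin{equation}\label{eqn:neg}
\text{for $i<0$, \ $R^i\to H^{\BM}_{2n-2i}(Z)$ is injective and $\rho(R^i)=B^i$.}
\end{equation}

Let $\kt$ run through the simple Hodge modules, up to Tate twist, that occur in the $\kp^j$. Let $W_\kt^j$ be the multiplicity space in $\kp^j$ of the twist of $\kt$ of weight $n+j$, or zero if there is no such twist. These are vector spaces over the division algebra $\End(\kt)$, and
\begin{equation}\label{eqn:blocks}
B=\prod_\kt\End\Big(\bigoplus_jW_\kt^j\Big).
\end{equation}

The next lemma matches the Tate twists on the two sides. Its last step uses the signature of the Mukai pairing, which is applied to Hodge numbers in \cite{Ab}.

\begin{lem}\label{lem:hodge}
For all $j$ we have $\kp_X^j\cong\kp_Y^j$. These modules vanish for $|j|>2$.
\end{lem}

\begin{proof}
A simple summand of $\kp_X^j$ with support $D$ contributes to $H^{n+j-\dim D}(X_s)$ for general $s\in D$. Hence $j\leq2\dim T-\dim D-n$ for some irreducible $T\subset X^\circ$ dominating $D$. By $(*)$, we get $j\leq2$. Equality forces $D=f(X^\circ)$ and $\dim D=n-2$. The same holds for $Y$, and hard Lefschetz gives the corresponding statements for negative $j$.

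By (\ref{eqn:unitary}), the total multiplicity of each $\kt$ is the same for $X$ and $Y$. A given $\kt$ occurs either in the degrees $\pm1$ or in the degrees $0,\pm2$, and its multiplicities are symmetric in $j$. So it suffices to prove $\kp_X^{-2}\cong\kp_Y^{-2}$.

We may assume that the general fibres are two-dimensional. Choose a smooth dense open $U\subset f(X^\circ)$ over which $f$ and $g$ are smooth, and a very general point $s\in U$. The two modules are the intermediate extensions of the variations of type $(0,0)$ with fibres $H^0(X_s)^\Gamma$ and $H^0(Y_s)^\Gamma$. We must compare these representations of $\pi_1(U,s)$.

Consider the representation
$$\Lambda_X=\big(H^0(X_s)\oplus\NS(X_s)_\QQ\oplus H^4(X_s)\big)^\Gamma$$
with the Mukai form $(r,c,t)\mapsto\int(c^2-2rt)$. The vectors $(r,r'\ell,-r\ell^2)$ with $r,r'\in H^0(X_s)^\Gamma$ form a positive definite subrepresentation $\Lambda_X^+$. Its orthogonal complement is negative definite by the Hodge index theorem. Define $\Lambda_Y^+\subset\Lambda_Y$ in the same way.

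Restriction to the fibres over $s$ respects composition and transposition. Moreover, $\dagger$ becomes the adjoint for the Mukai forms. So by (\ref{eqn:unitary}), $u$ induces an equivariant isomorphism $\Lambda_X\cong\Lambda_Y$ that multiplies the form by $|\Gamma|>0$. Composed with orthogonal projection, it gives $\Lambda_X^+\cong\Lambda_Y^+$. These are sums of two copies of $H^0(X_s)^\Gamma$ and of $H^0(Y_s)^\Gamma$, respectively. Hence the latter two are isomorphic.
\end{proof}

\subsection{} We now lift this to cycles. Nothing is known about the kernel of $\rho$ as a whole, but we only need its intersection with the ideal generated by correspondences of negative degree.

\begin{prop}\label{prop:lift}
There exist $\varphi\in qR^0p$ and $\psi\in pR^0q$ such that $\psi\varphi-p$ and $\varphi\psi-q$ are nilpotent.
\end{prop}

\begin{proof}
Let $J\subset R$ be the two-sided ideal generated by $R^{<0}$. Write $B=B'\times B''$, where $B'$ is the product of those factors in (\ref{eqn:blocks}) for which $W_\kt$ is non-zero in more than one degree.

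We claim that $\rho(J)=B'$. The inclusion $\rho(J)\subset B'$ is clear. Fix a factor $\End(W)$ of $B'$, and let $\pm m$, with $m>0$, be the extreme degrees of $W$. By (\ref{eqn:neg}), $\rho(J)$ contains $\Hom(W^j,W^k)$ for $k<j$. Composing $\Hom(W^m,W^{-m})$ with $\ell^m$ on either side shows that it contains $\End(W^{-m})$ and $\End(W^m)$. So it contains $\Hom(W^j,W^{-m})$ and $\Hom(W^m,W^k)$ for all $j$ and $k$. The compositions
$$W^j\longrightarrow W^{-m}\stackrel{\ell^m}{\longrightarrow}W^m\longrightarrow W^k$$
span $\Hom(W^j,W^k)$, which proves the claim.

Let $u_0$ and $w_0$ be the degree zero components of $u$ and $|\Gamma|^{-1}u^\dagger$. The ring $R/J$ vanishes in negative degrees. Hence (\ref{eqn:unitary}) gives
$$w_0u_0\equiv p,\qquad u_0w_0\equiv q\pmod J.$$
By Lemma \ref{lem:hodge}, $B'$ contains a degree zero isomorphism $b$ from the $X$-part to the $Y$-part. By the claim, we can choose $\varphi\in qR^0p$ and $\psi\in pR^0q$, congruent to $u_0$ and $w_0$ modulo $J$, with components $b$ and $b^{-1}$ in $B'$.

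Then $x=\psi\varphi-p$ lies in $J^0$. Its image $\rho(x)$ lies in $B'$ and has trivial component in $B'$, so $\rho(x)=0$. Thus $x$ acts trivially on all perverse cohomology sheaves of $h_*\QQ_V$. Some power $y$ of $x$ therefore has trivial class in $H^{\BM}_{2n}(Z)$. By the injectivity in (\ref{eqn:neg}),
$$yR^{<0}=R^{<0}y=0.$$
Finally, $J^0$ is spanned by products $r\,t\,r'$ of homogeneous elements, of total degree zero and with $\deg t<0$. If $\deg r'>0$, then $rt\in R^{<0}$. Otherwise $tr'\in R^{<0}$. In both cases $y(rtr')y=0$. Since $y\in J^0$, we obtain $y^3=0$. The same argument applies to $\varphi\psi-q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $S=A$. The maps $f$ and $g$ are the Albanese maps followed by isogenies.

In (i), condition $(*)$ holds for $S^\circ=S$. Choose cycles representing $\varphi$ and $\psi$ and view them as absolute correspondences. Then $p=\Delta_X$ and $q=\Delta_Y$. Some powers of $\psi\varphi-\Delta_X$ and $\varphi\psi-\Delta_Y$ are algebraically trivial, hence nilpotent. So $\psi\varphi$ and $\varphi\psi$ are invertible, and $\varphi\colon\hh(X)\to\hh(Y)$ is an isomorphism.

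In (ii), since $f(X)=g(Y)$, we can choose $S^\circ$ over which all fibres of $f$ and $g$ have dimension at most two. Extend cycles representing $\varphi$ and $\psi$ by taking closures. A power of $\psi\varphi-\Delta_X$ is then the sum of an algebraically trivial cycle and a cycle supported over $S\setminus S^\circ$. The second summand acts trivially on $\CH_0(X)$, because zero-cycles can be moved into $X^\circ$. So $\psi\varphi$ acts unipotently on $\CH_0(X)$, and likewise $\varphi\psi$ on $\CH_0(Y)$. Hence $\varphi_*$ is bijective.
\end{proof}

\section{Consequences and limitations}

We record some cases in which the hypothesis need only be checked on $X$, extend the result slightly, and prove Theorem \ref{thm:nil}.

\subsection{} An isomorphism of Chow motives induces isomorphisms of rational Chow groups and of rational Hodge structures in each degree. In particular, the Hodge numbers of $X$ and $Y$ agree in the following cases.

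\begin{cor}
Let $X$ be a smooth complex projective variety of dimension $n$. Assume that one of the following holds.
\begin{enumerate}
\item[(a)] An abelian variety acts on $X$ with orbits of codimension at most two.
\item[(b)] The class $-K_X$ is nef and $q(X)\geq n-2$.
\item[(c)] We have $n=3$ and $q(X)>0$.
\end{enumerate}
Then $\hh(X)\cong\hh(Y)$ for every smooth projective variety $Y$ with $\Db(X)\cong\Db(Y)$.
\end{cor}

\begin{proof}
Each condition passes to $Y$. The irregularity is a derived invariant \cite{PS}, and so is the nefness of $-K_X$ \cite{Ka}. By Rouquier's theorem and $q(X)=q(Y)$, the largest abelian subvarieties of $\Aut^0(X)$ and $\Aut^0(Y)$ have the same dimension.

Each condition also bounds the dimension of the Albanese fibres by two. In (a), an abelian subvariety $G\subset\Aut^0(X)$ acts on $\Alb(X)$ with finite kernel, by the Nishi--Matsumura theorem (see \cite{PS}). So $G\times X_s\to X$ is finite for every Albanese fibre $X_s$. In (b), the Albanese map is a locally trivial fibration onto $\Alb(X)$ by \cite{Cao}. In (c), it is non-constant.
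\end{proof}

\subsection{} The Albanese map can be combined with a pluricanonical or an anti-pluricanonical map. For every integer $m$, an equivalence with kernel $\ke$ identifies $H^0(X,\omega_X^m)$ with $H^0(Y,\omega_Y^m)$. For $(x,y)\in\Supp(\ke)$, a section vanishes at $x$ if and only if the corresponding section vanishes at $y$, see \cite[\S 4]{To}. Suppose that $\omega_X^m$ is globally generated. Then so is $\omega_Y^m$, and $\ke$ is supported on the fibre product of the induced maps $c_X$ and $c_Y$ to a projective space $\PP^r$.

Since $\Supp(\kf)\subset\Supp(\ke)$, the proof of Theorem \ref{thm:main}(i) applies with $S=S^\circ=A\times\PP^r$. It gives the following statement, in which $m=0$ is allowed.

\begin{thm}\label{thm:general}
Let $X$ and $Y$ be derived equivalent, with $\omega_X^m$ globally generated. If the maps $({\rm alb}_X,c_X)$ and $({\rm alb}_Y,c_Y)$ satisfy $(*)$, then $\hh(X)\cong\hh(Y)$. \qed
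\end{thm}

\subsection{} The proof of Theorem \ref{thm:nil} realizes an arbitrary correspondence as the pairing between two spherical functors. We write $F^L$ and $F^R$ for the adjoints of a Fourier--Mukai functor $F$, and $v(F)$ for the Mukai vector of its kernel. Two known results are needed.

The first is Orlov's gluing theorem \cite[\S 4]{OrGlue}. Let $T$ be a smooth projective variety and $\kg\in\Db(T\times T)$. Then there exist a smooth projective variety $Z$ and fully faithful Fourier--Mukai functors $F_1,F_2\colon\Db(T)\to\Db(Z)$ with
\begin{equation}\label{eqn:glue}
F_2^RF_1=0,\qquad F_1^RF_2\cong\Phi_\kg.
\end{equation}

The second concerns spherical functors, see \cite[\S 2]{Ad}. The direct image from a smooth divisor is spherical, and its cotwist is a shift of the tensor product with the normal bundle. If the cotwist of a spherical functor is a shift of the Serre functor, then its restriction to any admissible subcategory is again spherical.

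\begin{proof}[Proof of Theorem \ref{thm:nil}]
Assume (ii), and let $\Phi$ be an autoequivalence acting trivially on $H^*(X)$. The components $\delta_i$ of $\delta=v(\Phi)-\Delta_X$ are homologically trivial. So the matrix $(\delta_{k-l})$, with $|k|,|l|\leq\dim X$, is a nilpotent endomorphism of $\bigoplus_k\hh(X)(k)$. Correspondences of degree $k$ vanish for $|k|>\dim X$. Hence the entries in column $0$ of its $m$-th power are the components of $\delta^m$. Thus $\delta$ is nilpotent, which proves (i).

Now assume (i). It suffices to show that a homologically trivial endomorphism $\gamma_0$ of $\hh(T_0)$ is nilpotent, for $T_0$ smooth, projective and connected. Indeed, every Chow motive is a summand of a twist of such a motive, as one sees by blowing up a projective space. On $T=T_0\times\PP^1$ consider
$$\gamma=\gamma_0\otimes[{\rm pt}\times\PP^1]+{}^t\gamma_0\otimes[\PP^1\times{\rm pt}].$$
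It is homologically trivial and satisfies ${}^t\gamma=\gamma$. If it is nilpotent, then so is $\gamma_0$. After multiplying by a positive integer, we may assume $\gamma=v(\kg)$ for some $\kg\in\Db(T\times T)$.

Choose $Z$, $F_1$ and $F_2$ as in (\ref{eqn:glue}). Replacing $Z$ by $Z\times\PP^1$ if necessary, we arrange that $\dim Z-\dim T$ is even. Let $X=\PP(\ko_Z\oplus\omega_Z)$, and let $j\colon Z\to X$ be a section with normal bundle $\omega_Z$. The functors $G_i=j_*F_i$ are spherical, so their twists $\Theta_i$ are autoequivalences of $\Db(X)$ with
$$v(\Theta_i)=\Delta_X-v(G_i)\,v(G_i^R).$$

Let $g$ be the matrix with entries $g_{ik}=v(G_i^RG_k)$. We have $v(j^!j_*)=1-e^{K_Z}$. By Serre duality, $F_i^R(\omega_Z\otimes-)$ is an even shift of $\omega_T\otimes F_i^L(-)$. Taking left adjoints in (\ref{eqn:glue}) gives $F_1^LF_2=0$ and $F_2^LF_1\cong\Phi_\kg^L$. Therefore
$$g=\begin{pmatrix}1-e^{K_T}&\gamma\\-e^{K_T}\circ v(\Phi_\kg^L)&1-e^{K_T}\end{pmatrix}.$$
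The class $v(\Phi_\kg^L)$ is the product of ${}^t\gamma=\gamma$ with the exponential of a divisor class. So both off-diagonal entries are homologically trivial, and $\Theta_1$ and $\Theta_2$ commute on cohomology. By (i), the commutator
$$\Psi=\Theta_1\Theta_2\Theta_1^{-1}\Theta_2^{-1}$$
acts unipotently on $\CH^*(X)$.

It follows that $v(\Psi)-\Delta_X$ is nilpotent, by a standard argument of Bloch and Rost. Some power $\epsilon$ of it acts trivially on $\CH^*(X)$. As $\CC$ is a universal domain, $\epsilon$ acts trivially on $\CH^*(X_k)$ for every extension $k/\CC$. Filter $\CH_*(X\times X)$ by the dimension of the image of a cycle in the first factor. Then composition with $\epsilon$ lowers the filtration by one step, and so $\epsilon^{\dim X+1}=0$.

Consider the row $G=(v(G_1),v(G_2))$. We have $v(\Theta_i)\,G=G\,M_i$, where $M_i=1-E_{ii}\,g$ and $E_{ii}$ is the matrix unit. The entries of $g$, $M_1$ and $M_2$ have no components of negative degree, and their degree zero parts are
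$$\begin{pmatrix}0&\gamma\\-\gamma&0\end{pmatrix},\qquad\begin{pmatrix}1&-\gamma\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\gamma&1\end{pmatrix}.$$
In particular, $M_1$ and $M_2$ are invertible. Their commutator $M$ satisfies $v(\Psi)\,G=G\,M$. Its degree zero part $M_0\in{\rm SL}_2(\QQ[\gamma])$ has trace $2+\gamma^4$, so that
$$(M_0-1)^2=\gamma^4M_0.$$
For large $m$ we have $G\,(M-1)^{2m}=0$. Composing with the $v(G_i^R)$ gives $g\,(M-1)^{2m}=0$. The degree zero part of this identity yields $\gamma^{4m+1}=0$.
\end{proof}

\subsection{} For a simply connected Calabi--Yau threefold, the base $S$ is a point and $Z$ has dimension $n+3$. The component of degree $-1$ of the Mukai vector is then a cycle of codimension two, and Lemma \ref{lem:div} no longer applies. This is the first case of Orlov's conjecture that the present method leaves open.

\end{document}
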